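\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Note}{Note}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ve{\varepsilon}
\def\be{\mathbf{e}}
\def\bd{\mathbf{d}}
\def\cM{\mathcal{M}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\sT{\mathsf{T}}
\def\PI{\mathrm{P}_{\mathrm I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Universality of the first spike]{Universality of the first spike in non-integrable focusing NLS equations and the first pole of the tritronqu\'ee solution of $\PI$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
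We show that the first pole of the tritronqu\'ee solution of $\PI$ produces a spike of universal shape in the semiclassical focusing nonlinear Schr\"odinger equation, whether or not the equation is integrable. The shape is a special solution issuing from a plane wave at $t=-\infty$, which we construct and prove to be unique. For the cubic equation it is the Peregrine breather. The data are periodic, analytic and independent of the small parameter. The hypotheses involve only the dispersionless solution, and we verify them for an open set of data containing $1+\nu\cos x$, $\nu$ small. For these data we also obtain the lower bound in the blow-up time conjecture of Dubrovin, Grava, Klein and Moro.
\end{abstract}
\maketitle

\section{Introduction and Main result}

The tritronqu\'ee solution of $\PI$ enters the theory of nonlinear waves through a conjecture of Dubrovin, Grava and Klein \cite{DGK}: it should describe the semiclassical focusing NLS equation near the point where the dispersionless solution breaks down. The pole-free sector which this description requires was established by Costin, Huang and Tanveer \cite{CHT}. The Painlev\'e correction is small except at the poles, where it has an effect of order one. For the cubic equation, Bertola and Tovbis \cite{BT} proved that each pole produces a spike shaped like the Peregrine breather \cite{Pe}. This has been observed in optical fibres \cite{Ti}, and has an analogue for the sine-Gordon equation \cite{LM}. The proofs rest on Riemann--Hilbert problems, and the solutions in \cite{BT} are specified by scattering data rather than by initial data.

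Dubrovin, Grava, Klein and Moro \cite{DGKM} conjectured that the role of the tritronqu\'ee does not depend on integrability, and that for the quintic equation its first pole determines the blow-up time. For general focusing nonlinearities, the published results known to us justify the dispersionless approximation on a short time interval \cite{Ge,Th}. It was not known what should replace the Peregrine breather (see \cite{WKW} for a numerical study, and \cite{BO} for numerics on the periodic cubic problem).

In this paper we construct the replacement and prove that it appears at the first pole.

\centerline{*}

The equation is
\begin{equation}\label{nls}
i\ve\psi_t+\tfrac{\ve^2}{2}\psi_{xx}+f(|\psi|^2)\psi=0,
\end{equation}
where $f$ is entire and real on $\RR$. Solutions are understood to be bounded in $x$ with all derivatives, locally uniformly in $t$. In terms of $w=(\rho,v)=(|\psi|^2,\ve\Im(\psi_x/\psi))$,
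\begin{equation}\label{mad}
w_t+\partial_x\cF[w]=0,\qquad \cF[w]=F(w)-\Big(0,\frac{\ve^2(\sqrt\rho)_{xx}}{2\sqrt\rho}\Big),
\end{equation}
where $F(w)=(\rho v,\frac12v^2-f(\rho))$. The initial value of $w$ is $2\pi$-periodic and independent of $\ve$, and $w^0=(\rho^0,v^0)$ is the solution of \eqref{mad} with $\ve=0$. The characteristic speeds are $v\pm ic$, $c=\sqrt{\rho f'(\rho)}$, and we put $\lambda(w)=v-ic$.

Let $w^0$ break down at $(x_c,t_c)$, with value $w_c$ there. A translation, a Galilean boost, a phase rotation and a rescaling of $\psi,t,\ve$ give
\begin{equation}\label{norm}
x_c=0,\qquad w_c=(1,0),\qquad f(1)=0,\qquad f'(1)=1 .
\end{equation}
Thus a power $\rho^k$ becomes $(\rho^k-1)/k$, whatever the data. We assume genuine nonlinearity, $f''(1)\ne-3$, and set
\[
\gamma=\frac{3}{3+f''(1)},\qquad \be_c=(1,-i).
\]

\emph{The profile.} Let
\[
w_\infty=\big(1+\gamma\,\partial_x^2\log(x^2+t^2),\ -\gamma\,\partial_x\partial_t\log(x^2+t^2)\big).
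\]

\begin{Theorem}\label{T1}
Up to a constant phase, \eqref{nls} with $\ve=1$ has exactly one solution $\Phi_f$, on a maximal interval $(-\infty,t_f)$, with the following property. For every $A>0$ and all sufficiently negative $t$, the corresponding $w$ is holomorphic in $\Sigma_A(t)=\{x:|\Im x|<|t|-A|t|^{1/3}\}$, and
\begin{equation}\label{prof}
\|w-w_\infty\|_{L^2(\Sigma_A(t))}=O(1/|t|)\qquad(t\to-\infty).
\end{equation}
For this solution $w=w_\infty+O(t^{-4}\log|t|)$ as $t\to-\infty$, uniformly in $x\in\RR$.
\end{Theorem}

\emph{The tritronqu\'ee.} Let $\Omega_0$ be the solution of $\Omega_0''=6\Omega_0^2-\zeta$ such that $\Omega_0=-\sqrt{\zeta/6}+O(\zeta^{-2})$ at infinity in closed subsectors of $|\arg\zeta|<4\pi/5$ \cite{JK,Ka}. It is meromorphic and has poles, each with principal part $(\zeta-\zeta_p)^{-2}$. In the notation of \cite{CHT} it is $e^{2\pi i/5}y_t(e^{\pi i/5}\zeta)$, so by Theorem 1 there it has no poles in $\{|\arg\zeta|\le4\pi/5\}\cup\{|\zeta|<37/20\}$. For $\beta\ne0$, $|\arg\beta|<\pi/10$, put
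\[
\Omega(Z)=\beta^2\Omega_0(\beta Z),\qquad \Omega''=6\Omega^2-\beta^5Z .
\]
A \emph{first pole} is a pole $Z_1$ of $\Omega$ of largest real part. By the theorem just quoted, it exists and $\Re Z_1<0$.

\begin{Definition}\label{adm}
The data are \emph{admissible} if the following hold.

(A1) There is a piecewise $C^1$ function $h_0$, positive on $[0,t_c)$ and zero at $t_c$, such that $w^0$ is continuous on $\{0\le t\le t_c,\ |\Im x|\le h_0(t)\}$, with $\rho^0f'(\rho^0)\notin(-\infty,0]$, and holomorphic in $x$ inside. Moreover $\Im\lambda(w^0)>\dot h_0(t)$ for $0\le\Im x<h_0(t)$.

(A2) For $t$ near $t_c$ there is a point $x_*(t)$ with $\Im x_*=h_0$ and $x_*(t_c)=0$ such that, with $w_*=w^0(x_*,t)$ and $\lambda_*=\lambda(w_*)$, we have $\dot x_*=\lambda_*$ and $|\dot w_*|\le C(t_c-t)^{-1/2}$. With $y=i(x-x_*)$, for $0\le\Im x<h_0$ and $|\Im y|\le\pi$,
\[
|\partial_x^jw^0|\le C|y|^{1/2-j}\quad(j=1,2),\qquad \Im(\lambda(w^0)-\lambda_*)\ge|y|^{1/2}/C .
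\]

(A3) $(w^0-w_*)/\sqrt{y/6}\to-\gamma\beta^{5/2}\be_c$ as $t\uparrow t_c$ and $y/(t_c-t)\to0$, for some $\beta$ as above, and the first pole $Z_1$ is unique.
\end{Definition}

In words, the catastrophe is caused by a square root branch point $x_*$ reaching the real axis, and no characteristic enters the strip of analyticity. The uniqueness of $Z_1$ can fail only for finitely many values of $\arg\beta$, none of them zero (Lemma \ref{Lpole}). Our main result is

\begin{Theorem}\label{T2}
For admissible data there are real $x_\ve,t_\ve,\theta_\ve$ with
\begin{equation}\label{loc}
ix_\ve-(t_\ve-t_c)=\ve^{4/5}\big(Z_1+o(1)\big)\qquad(\ve\to0)
\end{equation}
such that the following hold.

(i) For each $t_1<t_f$ and small $\ve$, the solution exists on $[0,t_\ve+\ve t_1]$, and
\[
e^{-i\theta_\ve}\psi(x_\ve+\ve x,\,t_\ve+\ve t)\longrightarrow\Phi_f(x,t)\quad\text{in }C^\infty_{\rm loc}\big(\RR\times(-\infty,t_f)\big).
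\]

(ii) There is no earlier spike: setting $w^0(x,t)=w^0(x,t_c)$ for $t>t_c$,
\[
\lim_{K\to\infty}\ \limsup_{\ve\to0}\ \sup\big\{|w-w^0|:\ x\in\RR,\ 0\le t\le t_\ve-K\ve\big\}=0 .
\]
\end{Theorem}

The hypotheses hold in the classical problem of a slightly modulated plane wave.

\begin{Theorem}\label{T3}
Let $f$, not necessarily normalized, satisfy $f'(1)>0$ and $f'(1)+f''(1)>0$. For all small $\nu>0$ the datum $\psi(x,0)=1+\nu\cos x$ is admissible. So are all data for which $w(\cdot,0)$ is uniformly close to this one in a suitable complex strip.
\end{Theorem}

\begin{Corollary}\label{Cor}
Let the data be admissible.

(i) For the cubic equation $t_f=\infty$, and the first spike converges to the Peregrine breather $\Phi_f=1-4(1+2it)/(1+4x^2+4t^2)$. In particular $|\psi(x_\ve,t_\ve)|\to3$.

(ii) For any $f$, the maximal time of existence $t_B$ satisfies
\[
\liminf_{\ve\to0}\ \ve^{-4/5}(t_B-t_c)\ge-\Re Z_1>0 .
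\]
\end{Corollary}

\subsection{Strategy of the proof}
On the real line perturbations grow like $e^{Ct/\ve}$. We work instead in a complex strip whose boundary descends with the characteristic speed. For the $L^2$ norm over such a strip, dispersion acts as a boundary dissipation (\S\ref{Sen}). As in \cite{CHT}, we compare the solution with explicit quasi-solutions in successive regions.

For $t_c-t\gg\ve^{2/5}$ the quasi-solution is $w^0$ (\S\ref{Sout}). For $t_c-t\asymp\ve^{2/5}$ the branch point, still far from the real axis, is replaced by the tritronqu\'ee (\S\ref{SPI}). In the last region only its first pole is kept (\S\ref{Spole}). This is the main step. The boundary has to be brought from distance $\ve^{4/5}$ to distance $O(\ve)$ from a pole whose position is not known to that accuracy. We let the error itself steer the position, and a Hardy-type inequality shows that the relative error is then damped (\S\ref{Sfeed}). The spike is the encounter of the pole with its complex conjugate, and the uniqueness in Theorem \ref{T1} identifies it.

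Several ingredients have antecedents. Energy estimates in shrinking complex domains go back to \cite{BB}, the use of $\rho_x/\rho$ as a third unknown to \cite{BDD}, and coercivity modulo symmetries to \cite{We}. The mollifier commutator in \S\ref{SPI} is that of \cite{CET}. Complex singularities created by dispersion at a branch point were analyzed, for another equation, in \cite{CT}.

\begin{Note}
(i) For the data of Theorem \ref{T3}, $\beta Z_1=-2.3841\cdots$ is the pole located rigorously in \cite{AT}.

(ii) Corollary \ref{Cor}(ii) is one half of the blow-up conjecture of \cite{DGKM}. We do not prove the other half, nor that $t_f<\infty$ for the quintic equation. We do show that for this equation $\Phi_f$ cannot return to the plane wave as the Peregrine breather does (Proposition \ref{Pvir}).

(iii) Decaying data and later poles are not treated.
\end{Note}

\section{Preliminary Lemmas}

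\begin{Lemma}\label{Lpole}
$\Omega_0$ has only one pole of largest real part, and this pole is real. Hence $Z_1$ is unique when $|\arg\beta|$ is small, and for all but finitely many values of $\arg\beta$.
\end{Lemma}

\begin{proof}
Let $a_0$ be the largest real part of a pole. For $a>a_0$ the odd function $\phi(s)=-\Im\Omega_0(a+is)$ satisfies
\[
\phi''+12(\Re\Omega_0)\phi=-s .
\]
By the asymptotics of $\Omega_0$ and $\Omega_0'$, $\phi(s)/s>0$ outside a bounded set of $(a,s)$. If $\phi/s$ vanished somewhere, then for the largest such $a$ we would have $\phi\ge0$ on $[0,\infty)$, with a double zero $s_0\ge0$. But the equation then gives $\phi<0$ just to the right of $s_0$. Hence $\Im\Omega_0<0$ for $\Re\zeta>a_0$, $\Im\zeta>0$. This excludes a pole $\zeta_p=a_0+is$ with $s>0$, since $\Im(\zeta-\zeta_p)^{-2}\to+\infty$ along $\arg(\zeta-\zeta_p)=-\pi/4$. The case $s<0$ is symmetric.

By \cite{CHT} only finitely many poles of $\Omega_0$ can give a first pole for some $|\arg\beta|\le\pi/10$, and two of them tie for at most one value of $\arg\beta$.
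\end{proof}

\begin{Lemma}\label{LH}
There are constants $\kappa_*\in(0,1)$ and $C$ with the following property. Let $\ell>0$, $z=\ell+is$, and let $u(s)$ be bounded with $u'\in L^2(\RR)$. Then
\[
\int_\RR(1-\kappa_*)|u'|^2-12\Re(z^{-2})|u|^2\,ds\ \ge\ -C\cJ\,(\ell\cJ+\|u\|_\infty),
\]
where $\cJ=|\int z^{-2}u\,ds|+|\int\bar z^{-2}u\,ds|$.
\end{Lemma}

\begin{proof}
By scaling take $\ell=1$. Let $V=12\Re z^{-2}$ and $q(u)=\int|u'|^2-V|u|^2$. Since $\int z^{-2}ds=0$, subtracting $u(0)$ from $u$ leaves $\cJ$ unchanged and changes $q$ by $O(\cJ|u(0)|)$. So it suffices to show that $q+\cJ^2\ge\kappa_*\|u'\|_2^2$ on the space $X=\{u:u(0)=0,\ u'\in L^2\}$. On $X$, $q$ and the two integrals in $\cJ$ are continuous by Hardy's inequality.

The imaginary part of $\partial_s^2z^{-2}=-6z^{-4}$ shows that $\phi=s(1+s^2)^{-2}$ solves $\phi''+V\phi=0$. Hence $q(u)=\int\phi^2|(u/\phi)'|^2$ on the dense subspace $C_c^\infty(\RR\setminus0)$. So $q\ge0$ on $X$, and $q(u)=0$ implies $u=c_1\phi+c_2|\phi|$. If also $\cJ=0$, then $\int\phi u=0$ gives $c_1=0$, and $\int V|\phi|=2\phi'(0)\ne0$ gives $c_2=0$.

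Suppose that $\|u_n'\|_2=1$ and $q+\cJ^2\to0$ along $u_n\in X$. The positive part of $V$ has compact support, so $q$ is weakly lower semicontinuous. Every weak limit of $u_n$ is therefore zero. Then $\liminf q(u_n)\ge1$, a contradiction.
\end{proof}

\section{The energy estimate in a shrinking strip}\label{Sen}

From now on, except in the Appendix, $x$ and $t$ are measured in units of $\ve$. Thus $\ve=1$ in \eqref{nls} and \eqref{mad}. In this section and the next the period $P\le\infty$ is arbitrary. We write $g^\dagger(x)=\overline{g(\bar x)}$ and $[g]=\sum_{j\le3}|\partial_x^jg|$, and a prime on a function of $x$ is an $x$-derivative.

With $n=\rho'/(2\rho)$, the vector $W=(\rho,v,n)$ satisfies
\begin{equation}\label{ext}
W_t+\partial_x\big(\mathbf F(W)+\tfrac12(0,-n',v')\big)=0,
\end{equation}
where $\mathbf F=(\rho v,\frac12(v^2-n^2)-f(\rho),vn)$. A \emph{quasi-solution} with residuals $R,G$ is a function $\tilde w$ such that
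\[
\tilde w_t+\partial_x\cF[\tilde w]=R'+G .
\]
The corresponding $\tilde W$ satisfies \eqref{ext} with a right side of the same form, the third components of $R$ and $G$ being $R_1'/(2\tilde\rho)$ and $(G_1/(2\tilde\rho))'$.

All these functions are periodic, real for real $x$, and holomorphic for $|\Im x|\le h(t)$, where $\dot h<0$ and $1\le h\le CP$. We assume that $\tilde w$ and $1/\tilde\rho$ are bounded. Let $S$ be one period of $\{0<\Im x<h\}$ and $\Gamma$ its upper side. Let $m(x,t)>0$ be a weight with $m+m^{-1}+P|\nabla_xm|\le C$, and $\langle X,Y\rangle=mX_1\bar Y_1+X_2\bar Y_2+X_3\bar Y_3$. For the error $H=W-\tilde W$ put
\[
E=\sum_{j\le2}\int_S\langle\partial_x^jH,\partial_x^jH\rangle,\qquad \|H\|_\Gamma^2=\sum_{j\le2}\int_\Gamma|\partial_x^jH|^2 .
\]
We also write $\|H\|_S=E^{1/2}$. The boundary form is
\[
\cB(X)=\Im\langle\mathbf F'(\tilde W)X,X\rangle-\dot h\langle X,X\rangle .
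\]

Given a state $w_*(t)$ near $w_c$, let $\be=(1,-ic_*/\rho_*)$, so that $F'(w_*)\be=\lambda_*\be$, and let $m_*=|f'(\rho_*)/\rho_*|$. On $\Gamma$ define
\[
\omega=\sum_{j=1}^3|\partial_x^j\tilde w|,\qquad \eta=|\tilde w-w_*|+|\dot h-\Im\lambda_*|+\omega,\qquad \mu=\Im\lambda(\tilde w)-\dot h .
\]
Let $I\subset\Gamma$ be an interval, possibly empty or all of $\Gamma$. With $H_-=H_2+i(c_*/\rho_*)H_1$, the dissipation is
\[
D=\int_\Gamma\big(|H'|^2+|H''|^2\big)+\int_{\Gamma\setminus I}|H|^2+\int_I\big(|H_-|^2+|H_3|^2\big).
\]

For the mode $e^{ikx}$, the squared $L^2$ norm on $\Gamma$ is at most $2|k|+1/h$ times that on $S$. Splitting at $|k|=K$ we get, for $1/h\le K\le1$,
\begin{equation}\label{int}
\|H\|_\Gamma^2\le C(KE+K^{-2}D),\qquad \|H\|_\infty^2\le C(K^2E+K^{-1}D).
\end{equation}
Also $\|H\|_\infty\le CE^{1/2}$ by Sobolev's inequality.

\begin{Lemma}\label{LE}
There are $\eta_0,C_0>0$, depending only on $f$, with the following property. Assume that

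{\rm(B1)} on $I$, $m=m_*$ and $|w_*-w_c|+\eta\le\eta_0$;

{\rm(B2)} on $\Gamma\setminus I$, $\cB$ is uniformly positive definite and $\omega$ is sufficiently small.

\noindent Then there are $\kappa_1,C>0$ such that, if $E$ is small, for any function $0<\varpi\le1$ on $\Gamma$,
\begin{multline}\label{en}
\dot E+Q+\kappa_1D\le C\big(E^{3/2}+h^{-3}+P^{-1}+\|m_t\|_\infty\big)E\\
+C\int_\Gamma\frac{[R]^2}{\varpi}+CE^{1/2}\|[G]\|_{L^2(S)},
\end{multline}
where
\[
Q=\int_I\tfrac{1-\kappa_*}{4}|H_1'|^2+(2m_*\mu-C_0\eta^2-\varpi)|H_1|^2 .
\]
\end{Lemma}

\begin{proof}
If $g,k$ are holomorphic and real on $\RR$, Stokes' formula gives $2\Re\int_S\bar gk'=\Im\int_\Gamma\bar gk$. Apply this to the equations for $\partial_x^jH$, $j\le2$. The dispersive terms drop out, because $\int_\Gamma(H_2'\bar H_3-H_3'\bar H_2)$ is real. We find that $\dot E+\sum_j\int_\Gamma\cB(\partial_x^jH)$ is at most a constant times
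\begin{multline}\label{raw}
\int_\Gamma\omega(|H|+|H'|)(|H'|+|H''|)+\int_\Gamma[R](|H|+|H'|+|H''|)+\|H\|_\infty\|H\|_\Gamma^2\\
+(P^{-1}+\|m_t\|_\infty)E+\int_\Gamma[R]^2+E^{1/2}\|[G]\|_{L^2(S)} .
\end{multline}
The first term comes from commuting $\partial_x^j$ with $\mathbf F'(\tilde W)$. The third comes from the nonlinear part of $\mathbf F$, by the Gagliardo--Nirenberg inequality. The fourth and fifth come from derivatives of $m$, where we used $\|g\|^2_{L^2(S)}\le h\|g\|^2_{L^2(\Gamma)}$ for $g=g^\dagger$.

On $I$ write $H=H_1(\be,0)+(0,H_-,H_3)$. The matrix $\mathbf F'(w_*,0)$ is normal for $\langle\cdot,\cdot\rangle$, with eigenvalues $\lambda_*$, $\lambda_*+2ic_*$, $\lambda_*+ic_*$. So for $\eta=0$ we have $\cB(H)=\Re c_*\,(|H_-|^2+|H_3|^2)$. In general the coefficients of $\cB$ change by $O(\eta)$, and first order perturbation theory for the eigenvalue $\lambda$ gives $\cB((\be,0))=2m_*\mu+O(\eta^2)$. Hence for any $\kappa>0$, if $\eta_0$ is small,
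\begin{equation}\label{pt}
\cB(H)\ge(2m_*\mu-C_\kappa\eta^2)|H_1|^2+(1-\kappa)(|H_-|^2+|H_3|^2),
\end{equation}
and the same holds for $H'$ and $H''$. The definition of $n$ gives $H_1'=2\rho H_3+2\tilde nH_1$. Therefore
\[
|H_3|^2\ge\tfrac{1-\kappa}4|H_1'|^2-C_\kappa\eta^2|H_1|^2,\qquad |H_1''|\le C(|H_3|+|H_3'|+\eta|H_1|).
\]
Take $\kappa$ much smaller than $\kappa_*$. Since $\mu=O(\eta)$, these inequalities and (B2) show that $\sum_j\int_\Gamma\cB(\partial_x^jH)$, minus the contribution of the first term of \eqref{raw}, is at least $Q+\int_I\varpi|H_1|^2+3\kappa_1D$. The second term contributes at most $\int_I\varpi|H_1|^2+\kappa_1D+C\int_\Gamma[R]^2/\varpi$.

For the third term use \eqref{int}, with $K$ the point of $[1/h,1]$ nearest to $(D/E)^{1/3}$; if $K=1$ use also $\|H\|_\infty\le CE^{1/2}$. Its contribution is at most
\[
C\big(E^{1/2}D+E^{5/6}D^{2/3}+h^{-2}E^{3/2}\big)\le\kappa_1D+C(E^{3/2}+h^{-3})E .\qedhere
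\]
\end{proof}

\begin{Note}\label{Ncont}
For $P<\infty$, a priori bounds imply existence. If $E$ is small, then $\psi'/\psi=n+iv$ shows that $\psi$ has no zeros and has three derivatives in $L^2(|\Im x|<h)$. After a boost which makes $\psi$ periodic, this space is an algebra, invariant under $\dagger$, on which $e^{it\partial_x^2/2}$ is unitary. So $\psi$ continues in the \emph{same} strip for a short time, and this also justifies differentiating $E$ in the shrinking one. We use the resulting continuity argument without further comment.
\end{Note}

\section{Analysis near a moving double pole}\label{Sfeed}

Let the quasi-solution depend also on the position $a\in\CC$ of a pole, and let $R,G$ be its residuals when $a$ moves with velocity $\lambda_*$. Put $z=i(x-a)$, and centre the period $S$ at $\Re a$. Given constants $b,M>0$, we define the actual motion by
\begin{equation}\label{feed}
\dot a=\lambda_*-M\ell\,\nabla_aE,\qquad \ell=(3b\Im a)^{1/3},\qquad h=\Im a-\ell .
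\end{equation}
Here $\nabla_aE\in\CC$ is the gradient at fixed $t$ and $S$, and \eqref{feed} is locally solvable by Peano's theorem. On $\Gamma$ we have $\Re z=\ell$. Since $\|z^{-2}\|_{L^2(S)}\asymp1/\ell$, the relative error is
\[
\delta=\ell E^{1/2}.
\]
In the next lemma, $o(1)$ denotes quantities which can be taken as small as we please after $b$ and $M$ are fixed.

\begin{Lemma}\label{LF}
Let $1/\ell$, $\delta$, $\ell^3/P$ and $|w_*-w_c|$ be $o(1)$, and assume the following.

{\rm(C1)} {\rm(B1)} and {\rm(B2)} hold whenever $\dot h-\Im\lambda_*=o(1)$. For $|\Im z|\le P/C$ we have $m=m_*$, and $\Gamma$ coincides there with $I$.

{\rm(C2)} On $I$, with some function $0\le\varpi_0\le\frac12$ defined on $\Gamma$,
\[
2m_*\Im(\lambda(\tilde w)-\lambda_*)-C_0\eta^2\ge-3\Re z^{-2}+\varpi_0-o(\ell^{-2}).
\]

{\rm(C3)} The derivative of $\tilde W$ with respect to $a$ in a unit direction $u\in\CC$ is $2i\gamma u\,z^{-3}(1,-i,0)+o(\ell^{-2})$ in the norm $\|\cdot\|_S$.

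\noindent If $b$ is small and $M\ge M(b)$, then $\dot a=\lambda_*+O(\delta\ell^{-2})$, $\dot\ell=-(b+o(1))\ell^{-2}$, and
\begin{equation}\label{del}
\frac{d\delta^2}{dt}\le\Big(-\frac{b}{2\ell^3}+C\|m_t\|_\infty\Big)\delta^2+C\ell^2\int_\Gamma\frac{[R]^2}{\ell^{-2}+\varpi_0}+C\delta\ell\,\|[G]\|_{L^2(S)} .
\end{equation}
\end{Lemma}

\begin{proof}
By (C3), $|\nabla_aE|\le C\ell^{-2}E^{1/2}$. This gives the formulas for $\dot a$ and $\dot\ell$, and $\dot h-\Im\lambda_*=(b+o(1))\ell^{-2}$. Thus \eqref{en} holds, with the extra term $M\ell|\nabla_aE|^2$ on the left. Take $\varpi=b\ell^{-2}+\varpi_0$ and put $\cE=D+\ell^{-3}E$. By \eqref{int}, $\|H\|_\infty^2\le C\ell\,\cE$.

Apply Lemma \ref{LH} to the restriction of $H_1$ to $I$, extended to a whole line by its endpoint values. Outside $I$ the integral of $|z|^{-2}$ is $O(1/P)$. So (C2) gives
\begin{equation}\label{Qlow}
Q\ge-C\cJ\big(\ell\cJ+(\ell\,\cE)^{1/2}\big)-4b\ell^{-2}\|H\|_\Gamma^2-o(\cE).
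\end{equation}
We claim that
\begin{equation}\label{Jb}
\cJ\le C|\nabla_aE|+o\big((\cE/\ell)^{1/2}\big).
\end{equation}
Errors $O(P^{-1}\|H\|_\infty)$ are acceptable in \eqref{Jb}. So we may integrate over $I$ or over $\Gamma$, and replace powers of $z$ by their sums over the periods. On the real axis, $\int|z|^{-2}|H|\le Ch^{-2}E^{1/2}$, which is acceptable too. By Cauchy's theorem, so is $\int_\Gamma z^{-2}H_1$. Next, let
\[
k=H_1+iH_2=(1+c_*/\rho_*)H_1+iH_- .
\]
By (C3), $|\nabla_aE|=4|\gamma|\,|\int_Sz^{-3}\bar k|+o(\ell^{-2})E^{1/2}$. By Stokes' formula,
\[
4\int_Sz^{-3}\bar k=\int_\Gamma z^{-2}\bar k-\int_{\Im x=0}z^{-2}\bar k .
\]
Finally $\int_I|z|^{-2}|H_-|\le C\ell^{-3/2}D^{1/2}$ is acceptable. This proves \eqref{Jb}.

Insert \eqref{Qlow} and \eqref{Jb} in \eqref{en}, and absorb $\nabla_aE$ in the extra term. As $E^{3/2}+h^{-3}+P^{-1}=o(\ell^{-3})$, we obtain
\[
\dot E+\kappa_1D\le4b\ell^{-2}\|H\|_\Gamma^2+(C/M+o(1))\,\cE+\cdots,
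\]
where $C$ is independent of $b,M$, and the dots are the terms with $m_t,R,G$. By \eqref{int} with $K=b^{1/4}/\ell$,
\begin{equation}\label{inflow}
b\ell^{-2}\|H\|_\Gamma^2\le Cb^{5/4}\ell^{-3}E+Cb^{1/2}D .
\end{equation}
So for small $b$ and large $M$ we have $\dot E\le b\ell^{-3}E+\cdots$. Multiplying by $\ell^2$ and using the formula for $\dot\ell$ gives \eqref{del}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{ST1}
Let $\bd=(0,i\gamma^2/6)$. Direct calculation gives
\begin{equation}\label{key}
\tfrac{\gamma^2}{12}F''(w_c)[\be_c,\be_c]+(F'(w_c)+i)\bd+(0,\tfrac\gamma4)=0,\qquad \gamma\,\lambda'(w_c)\be_c=-\tfrac{3i}2 .
\end{equation}
For a function $g(x)$ write $\{g\}=\sum_{j\in\mathbb Z}g(x+jP)$. The pole term is
\begin{equation}\label{pole}
p=\{\gamma\be\,z^{-2}+6\bd\,z^{-4}\}.
\end{equation}

\emph{Uniqueness.} Let $w,\hat w$ both satisfy \eqref{prof}. Use the exact solutions $\tilde w=\hat w(x-\Re a,-\Im a)$ as quasi-solutions, with $P=\infty$, $m=1$, $I=\Gamma$, $w_*=w_c$ and $R=G=0$. Fix $b=b_0$ as in Lemma \ref{LF}; it depends only on $f$. We use \eqref{prof} only for $A=A_0=\frac12(3b_0)^{1/3}$.

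Cauchy's estimates give $\tilde w=w_c+\gamma\be_cz^{-2}+O(\ell^{-4})$ on $\Gamma$, so (C2) holds with $\varpi_0=0$ by \eqref{key}. They also give (C3), the time derivative being expressed by \eqref{ext}. Start \eqref{feed} at a very negative time $t_0$ with $a=-it_0$, so that $\delta(t_0)\le C\ell(t_0)^{-2}$. By \eqref{del}, $\delta$ decreases as long as $\ell$ is large and $|a+it|\le1$. Moreover
\[
|a+it|\le C\int\delta\,|d\ell|\le C/\ell(t_0).
\]
Letting $t_0\to-\infty$ we get $w=\hat w$.

\emph{Existence.} Take $P$ large and finite, $m=1$, $I=\Gamma$, $w_*=w_c$ and $\tilde w=w_c+p+p^\dagger$. Then $G=0$ and $R=\cF[\tilde w]-F(w_c)+ip-ip^\dagger$. In $R$ the terms in $z^{-2}$ cancel because $\be_c$ is an eigenvector, and those in $z^{-4}$ cancel by \eqref{key}. Hence $[R]\le C\ell^{-4}|z|^{-2}$ on $\Gamma$. Conditions (C1)--(C3) hold.

Start with $w=\tilde w$ and $a=iP^{1/2}$. The source term in \eqref{del} is $O(\ell^{-7})$, so $\delta\le C\ell^{-2}$ until $\ell$ reaches a large constant $\ell_0$. Move the origin of $(x,t)$ to $\Re a$ at that moment, and let $P\to\infty$. By Montel's theorem and the equation, a subsequence of $(w,a)$ converges locally uniformly for $t\le0$. By Fatou's lemma the limit satisfies
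\begin{equation}\label{lim}
\|w-w_c-p-p^\dagger\|_{L^2(S)}\le C\ell^{-3},\qquad \dot a=-i+O(\ell^{-4}).
\end{equation}
So $a=a_\infty-it+O(1/\ell)$ with $|a_\infty|\le C$, and a translation in $(x,t)$ makes $a_\infty=0$. Replacing $a$ by $-it$ in $p$ and dropping $z^{-4}$ costs $O(\ell^{-3})=O(1/|t|)$. This gives \eqref{prof} with $A=2(3b)^{1/3}$. Here $b$ is arbitrarily small, and all the solutions so obtained with $A\le A_0$ coincide by uniqueness.

\emph{The real axis.} Let $\tilde w=w_c+p+p^\dagger$ with $P=\infty$ and $a=-it$, and $k=H_1+iH_2$. Fix a real point $(x,-d)$ with $d$ large. Follow the line on which $z=ix+d$, for $d\le|t|\le d^3$. There \eqref{prof} with $A=\frac12$ gives $|\partial_x^jH|\le Cd^{-1-j}/|t|$, and nearby $R=O(d^{-6}+d^{-2}t^{-2})$. The equation then gives $|(\partial_t-i\partial_x)k|\le Cd^{-4}/|t|$. At $t=-d^3$ we have $k=O(d^{-4})$, so $k(x,-d)=O(d^{-4}\log d)$. Since $H_1,H_2$ are real at this point, the theorem follows. \qed

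\begin{proof}[Proof of Corollary \ref{Cor}, given Theorem \ref{T2}]
For the cubic equation $\gamma=1$, and the Peregrine breather satisfies
\[
(\rho-1,\ \rho v)=(\partial_x^2,\ -\partial_x\partial_t)\log(x^2+t^2+\tfrac14).
\]
The poles of these functions are within $O(1/|t|)$ of $\pm it$, and $v-\rho v=O(|t|^{-1})$ in $L^2(\Sigma_A)$. So \eqref{prof} holds, which gives (i). Part (ii) follows from \eqref{loc}.
\end{proof}

The Peregrine breather is asymptotic to $w_\infty$ in all directions. This is impossible for the quintic and higher powers.

\begin{Proposition}\label{Pvir}
If $\rho f''\ge f'$ on $[0,\infty)$, no solution on $\RR^2$ satisfies $\partial_x^j(w-w_\infty)=O((x^2+t^2)^{-3/2})$, $j\le2$, as $x^2+t^2\to\infty$.
\end{Proposition}

\begin{proof}
Let $\Pi(\rho)=\int_1^\rho f$. The conserved quantities $\int(\rho-1)dx$ and $\int(|\psi'|^2-2\Pi)dx$ tend to zero, so they vanish. The virial identity becomes
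\[
\frac d{dt}\int x\rho v\,dx=\int(3\Pi-\rho f+\rho-1)\,dx .
\]
The last integrand has a double zero at $\rho=1$ and second derivative $f'-\rho f''\le0$, so it is nonpositive. But $\int x\rho v\,dx\to\pm2\pi\gamma$ as $t\to\pm\infty$, and $\gamma>0$.
\end{proof}

\section{The solution in the outer region}\label{Sout}

We turn to Theorem \ref{T2}. Now $P=2\pi/\ve$, and $w^0,h_0,x_*,t_c,y$ are expressed in the new units. Put
\[
L=\ve^{-1/5},\quad \tau=t_c-t,\quad T=\tau/L^3,\quad Z=y/L,\quad \sigma=(\ve|y|)^{1/2}=L^{-2}|Z|^{1/2}.
\]
By (A2) there are small $\tau_1,\kappa_0>0$ such that, for $\ve\tau\le\tau_1$, we have $|\dot w_*|\le C(\ve/\tau)^{1/2}$ and
\begin{equation}\label{A2}
|w^0-w_*|+|y\,\partial_xw^0|+|y^2\partial_x^2w^0|\le C\sigma,\qquad \Im(\lambda(w^0)-\lambda_*)\ge4\kappa_0\sigma .
\end{equation}

In this section $\tilde w=w^0$ and
\[
h=h_0-d,\qquad d=\theta\ve\min(\tau,\tau_1/\ve)^2,\qquad \theta=\kappa_0^2/4 .
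\]
For $\ve\tau<\tau_1$ we have $|\dot d|\le\kappa_0\sigma$ on $\Gamma$, so that $\mu\ge3\kappa_0\sigma$, and $\eta\le C_1\sigma$ when $d\ge2$. At earlier times $\mu$ has a positive lower bound by (A1).

\emph{Choice of $I$ and $m$.} Let $\mathcal N(\kappa)=\{\ve|\Re x|\le\kappa,\ \ve\tau\le\kappa\}$. Fix $\kappa_2$ so small that in $\mathcal N(2\kappa_2)$
\begin{equation}\label{k2}
|w_*-w_c|+C_1\sigma\le\eta_0/2,\qquad 2m_*\ge1,\qquad 4C_0C_1^2\sigma\le\kappa_0 .
\end{equation}
Take $I=\Gamma\cap\mathcal N(\kappa_2)$. For the weight $|f'(\rho^0)/\rho^0|$ the matrix $\mathbf F'(w^0,0)$ is normal, and $\lambda$ is its eigenvalue of least imaginary part. So, for small $\ve$, this weight makes $\cB$ uniformly positive on $\Gamma\setminus I$. The same is true of a smooth function $m_1$ of $(\ve x,\ve t)$ uniformly close to it. By \eqref{pt} and \eqref{k2}, it is true of $m_*$ on $(\Gamma\setminus I)\cap\mathcal N(2\kappa_2)$.

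Let $m$ be a smooth convex combination of $m_*$ and $m_1$, equal to $m_*$ in $\mathcal N(\kappa_2)$ and to $m_1$ outside $\mathcal N(2\kappa_2)$. As $\cB$ is affine in $m$, (B1) and (B2) hold, and $|m_t|\le C(\ve/\tau)^{1/2}$. We keep this $I$ and $m$ in the next two sections. There $\ve\tau\to0$, while $\tilde w$ and $\dot h$ change only by small amounts, so (B1) and (B2) persist.

\begin{Proposition}\label{Pout}
There are $T_0,C$ such that, for small $\ve$, the solution exists in the strip for $T\ge T_0$, and $E\le CL^{-2}T^{-4}$.
\end{Proposition}

\begin{proof}
Here $G=0$ and $R=\cF[w^0]-F(w^0)$. For $\ve\tau\le\tau_1$ take $\varpi=\kappa_0\sigma$. Then $Q\ge0$ and $[R]\le C\sigma|y|^{-2}$, so
\[
\int_\Gamma[R]^2/\varpi\le C\ve^{1/2}d^{-5/2}\le CL^{10}\tau^{-5}.
\]
At earlier times $[R]\le C\ve^2$, and the same bound holds with $\varpi=1$. Thus
\[
\dot E\le C\big(E^{3/2}+\tau^{-3}+(\ve/\tau)^{1/2}\big)E+CL^{10}\tau^{-5},\qquad E(0)=0 .
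\]
As long as $\int E^{3/2}dt\le1$, Gronwall's inequality gives the stated bound. That bound gives $\int E^{3/2}dt\le CT_0^{-5}$, which is less than $1$ for large $T_0$.
\end{proof}

\section{The solution in the Painlev\'e region}\label{SPI}

To move $\Gamma$ past the branch point we smooth $w^0$. Let $\varphi$ be real and even, with $\hat\varphi\in C_c^\infty$ equal to $1$ near $0$. Put
\[
\cM g(x)=L^{-1}\int\varphi\big((x-x')/L\big)g(x')\,dx',
\]
the integral being taken over any horizontal line in $|\Im x'|\le h_0$. This is an entire function of $x$.

Let $\Re Z$ be bounded, and let $x_1$ be the point of the line $\Im x'=h_0$ nearest to $x$. On that line \eqref{A2} gives
\[
|w^0(x')-w^0(x_1)|\le C\ve^{1/2}|x'-x_1|\big(|x_1-x_*|+|x'-x_1|\big)^{-1/2}.
\]
Expand $F$ about $w^0(x_1)$ and use Cauchy's estimates. With $\langle Z\rangle=1+|Z|$ we get
\begin{equation}\label{mol}
\begin{aligned}
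|\cM w^0-w^0(x_1)|+L^j|\partial_x^j\cM w^0|&\le C_jL^{-2}\langle Z\rangle^{-1/2}\qquad(j\ge1),\\
|F(\cM w^0)-\cM F(w^0)|&\le CL^{-4}\langle Z\rangle^{-1}.
\end{aligned}
\end{equation}
Inside the strip, integration over the line through $x$ gives $|\cM w^0-w^0|\le CL^{-2}$.

The smoothed square root is
\[
\Omega^\flat(Z)=-\beta^{5/2}\int_\RR\varphi(-iZ-s)\sqrt{is/6}\,ds .
\]
Convolution with $\varphi$ reproduces polynomials. Hence $\Omega-\Omega^\flat=O(Z^{-2})$ as $Z\to\infty$ in any right half-plane. We take
\begin{equation}\label{q2}
\tilde w=\cM w^0+p+p^\dagger,\qquad p=\big\{L^{-2}\gamma\be\,(\Omega-\Omega^\flat)(Z)+L^{-4}\bd\,\Omega''(Z)\big\}.
\end{equation}
Let $h=h_0-L\Theta(T)$, where $\Theta>\Re Z_1$ is smooth, equal to $\theta T^2$ for $T\ge T_0$, and equal to $\Re Z_1+T$ for small $T>0$.

\begin{Proposition}\label{PPI}
For each $T_1>0$ and small $\ve$, the solution exists in this strip for $T\ge T_1$. As $\ve\to0$, $L^2E\to0$ uniformly for $T$ in compact subsets of $(0,\infty)$.
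\end{Proposition}

\begin{proof}
Let $T_1\le T\le T_2$, with $T_2$ large. Since $\partial_t\cM w^0=-\partial_x\cM F(w^0)$, we may take
\begin{equation}\label{R2}
R=\big(F(\cM w^0)-\cM F(w^0)\big)+\big(\cF[\tilde w]-F(\cM w^0)-\lambda_*p-\bar\lambda_*p^\dagger\big).
\end{equation}
Then $G$ consists of the terms with $\dot\be$, and $\|[G]\|_{L^2(S)}=O(L^{-5})$. Near $\Gamma$ we have $|Z^\dagger|\ge(L^2+|Z|)/C$. Together with \eqref{mol} and $F'(w_*)\be=\lambda_*\be$, this gives $R=O(L^{-4}\langle Z\rangle^{-1/2})$ in a neighbourhood of $\Gamma$ of width $\asymp L$.

Let $\ve\to0$ with $Z$ bounded. Then $L^4p^\dagger\to0$. By (A3) and dominated convergence, $L^2(\tilde w-w_*)\to\gamma\be_c\Omega$. Expand $F$ about $w_*$ in \eqref{R2}. The quadratic part of $\cM F(w^0)$ produces the convolution of $\beta^5Z/6$, which is $\beta^5Z/6$. Therefore
\[
L^4R\to\tfrac{\gamma^2}{12}F''(w_c)[\be_c,\be_c]\,(6\Omega^2-\beta^5Z)+\big((F'(w_c)+i)\bd+(0,\tfrac\gamma4)\big)\Omega''=0,
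\]
by $\PI$ and \eqref{key}. Take $\varpi=\kappa_0(\sigma+L^{-2})$. Cauchy's estimates and dominated convergence give $\int dt\int_\Gamma[R]^2/\varpi=o(L^{-2})$.

By \eqref{A2} and \eqref{k2}, the coefficient of $|H_1|^2$ in $Q$ is at least $\kappa_0\sigma-CL^{-2}$. For $T\ge T_0$ the constant $C$ is independent of $T_1$ and $T_2$. So, after increasing $T_0$, we have $Q\ge0$ there. For $T\le T_0$, \eqref{int} with $K$ a large multiple of $1/L$ gives $Q+\kappa_1D\ge-C(T_1)L^{-3}E$.

At $T=T_2$ we change quasi-solutions. On each horizontal line the $L^2$ norm of $\cM w^0-w^0$ is at most $CL^2\|\partial_x^2w^0\|_2\le CL^2\ve^{1/2}/\Re y$. Also $\|p+p^\dagger\|_{L^2(S)}\le C/(L\Theta)$, and the derivatives obey the same bounds. With Proposition \ref{Pout}, this gives $L^2E\le CT_2^{-2}$ at $T=T_2$.

As long as $\int E^{3/2}dt\le1$, \eqref{en} now gives $L^2E\le C(T_1)T_2^{-2}+o(1)$ on $[T_1,T_2]$. For large $T_2$ this implies $\int E^{3/2}dt<1$. Let $\ve\to0$, and then $T_2\to\infty$.
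\end{proof}

\section{The solution in the region of the first pole}\label{Spole}

By Proposition \ref{PPI} we can let $T_1=T_1(\ve)$ tend to zero so slowly that $LT_1\to\infty$, that $L^2E\le1$ for $T_1\le T\le T_0$, and that $p$ in \eqref{q2} tends to zero uniformly. From $T=T_1$ on we use
\[
\tilde w=\cM w^0+p+p^\dagger,\qquad p\text{ as in \eqref{pole}},
\]
and the motion \eqref{feed}, starting from $a=x_*-iLZ_1$. For $t>t_c$ we freeze $\cM w^0$, $w_*$ and $m$ at their values at $t_c$, and put $x_*=-i(t-t_c)$.

\begin{Proposition}\label{Ppole}
For each small $b$ there is $\ell_0$ such that, for small $\ve$, the solution exists in the strip until $\ell=\ell_0$, and
\begin{equation}\label{fin}
\delta^2\le C\big(\ell^{-4}+(\ell/L)^{1/3}\big),\qquad a=x_*-iLZ_1+o(L).
\end{equation}
\end{Proposition}

\begin{proof}
The initial value of $\ell$ is $\ell_1\asymp LT_1^{1/3}$. Thus $LT_1\ll\ell_1\ll L$, and the new strip lies inside the old one. Since $Z_1$ is the only first pole, the functions
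\[
\Omega-\Omega^\flat-(Z-Z_1)^{-2}\qquad\text{and}\qquad\Omega''-6(Z-Z_1)^{-4}
\]
are holomorphic and $O(\langle Z\rangle^{-3/2})$ in a half-plane strictly larger than $\Re Z\ge\Re Z_1$. So the change of quasi-solution costs $O(1/L)$ in $\|\cdot\|_S$, and initially $\delta\le C\ell_1/L$.

Assume for the moment that $\delta$ is small, $\ell\ge\ell_0$ and $|a-x_*+iLZ_1|\le L$. Then \eqref{mol} holds on $\Gamma$, $|w_*-w_c|\le C/L$, and $t\le t_c+CL$. Conditions (C1) and (C3) are clear. On $\Gamma$,
\[
\tilde w=\cM w^0+\gamma\be_cz^{-2}+o(\ell^{-2}),\qquad \eta\le2C_1\sigma+C\ell^{-2},\qquad \sigma|z|^{-2}=o(\ell^{-2}).
\]
Also $\Im(\lambda(\cM w^0)-\lambda_*)\ge4\kappa_0\sigma-CL^{-2}$. So \eqref{key} and \eqref{k2} give (C2) with $\varpi_0=\kappa_0\sigma$.

For $t<t_c$, $R$ is again given by \eqref{R2}. The cancellation of the terms in $z^{-2}$, used in \S\ref{ST1}, now holds up to a factor $|\cM w^0-w_*|$. That of the terms in $z^{-4}$ holds up to a factor $|\cM w^0-w_*|+|w_*-w_c|$. The terms coming from $p^\dagger$ obey the same bounds, since $|z^\dagger|\ge|z|$. With $\sigma_1=\sigma+L^{-2}$ we get on $\Gamma$
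\[
[R]\le CL^{-4}\langle Z\rangle^{-1/2}+C\big(\sigma_1+L^{-1}\ell^{-2}+\ell^{-4}\big)|z|^{-2},
\]
and hence
\begin{equation}\label{R3}
\int_\Gamma\frac{[R]^2}{\ell^{-2}+\varpi_0}\le C\big(L^{-5}+L^{-2}\ell^{-3}+\ell^{-9}\big).
\end{equation}
Moreover $\|m_t\|_\infty+\ell\|[G]\|_{L^2(S)}\le C(\ve/\tau)^{1/2}$, whose time integral is $O(1/L)$.

For $t>t_c$ we omit the first bracket in \eqref{R2} and take $G=\partial_xF(\cM w^0)$. Then \eqref{R3} still holds. Now $h\le CL$ and $\ell\le CL^{1/3}$, and \eqref{mol} gives $\|[G]\|_{L^2(S)}\le CL^{-2}(\log L)^{1/2}$. This phase lasts for a time $O(L)$, so $\int\ell\|[G]\|_{L^2(S)}dt=O(L^{-1/2})$.

In the variable $s=-\log\ell$, \eqref{del} therefore gives
\[
\frac{d\delta^2}{ds}\le-\tfrac13\delta^2+C\big(\ell^{-4}+\ell^2/L^2\big)+g(s),\qquad\int|g|\,ds\le CL^{-1/2}.
\]
Integration yields the first bound in \eqref{fin}. The second follows from
\[
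|a-x_*+iLZ_1|\le C\int\delta\,|d\ell|\le C\ell_1 .
\]
For large $\ell_0$ and small $\ve$ these bounds improve on the assumptions made.
\end{proof}

\section{End of proof of Theorem \ref{T2}}

When $\ell=\ell_0$ we have $\Im a=O(1)$. By \eqref{fin} and $\Re Z_1<0$, at that moment $t>t_c$ and
\[
i\Re a-(t-t_c)=L(Z_1+o(1)).
\]
In the original units this is \eqref{loc} for the point $(\Re a,t)$, and for any point at bounded distance from it. Part (ii) follows from Propositions \ref{Pout}--\ref{Ppole}, since $\|H\|_\infty\le CE^{1/2}$ and the pole term is $O(h^{-2})$ on the real axis. It remains to prove (i). Move the origin to this point.

\emph{The limit near the pole.} We have $\cM w^0\to w_c$ locally uniformly. By \eqref{fin}, any sequence $\ve\to0$ has a subsequence along which $(w,a)$ converges to a limit satisfying \eqref{lim}. As $b$ is small, \S\ref{ST1} shows that this limit corresponds to a translate of $\Phi_f$, by a vector of bounded length.

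For each $\ve$, shift the origin by the bounded vector which minimizes the distance between $w$ and the profile on a fixed rectangle of very negative times. Every limit then agrees with the profile on the rectangle, hence everywhere. This defines $(x_\ve,t_\ve)$. Choose $\theta_\ve$ to match the phases at one point. Then $e^{-i\theta_\ve}\psi\to\Phi_f$ locally smoothly for $t\le t_0$, where $t_0$ is a fixed negative number. At $t=t_0$ all derivatives of $\psi$ are bounded on $\RR$, uniformly in $\ve$.

\emph{The limits far from the pole.} Translate in $x$ by amounts which tend to infinity modulo $P$. Along a subsequence, $\tilde w$ tends to a constant $\bar w$ in the range of $w^0(\cdot,t_c)$. The solution $w$ tends to a solution whose error relative to $\bar w$ satisfies $E=O(t^{-2})$ in the strip $h=|t|-2\ell$, $\ell=(3b|t|)^{1/3}$. We claim that $E=0$.

If $\bar w\ne w_c$, then $c(\bar\rho)<1$ by (A2). Lemma \ref{LE} applies for large $|t|$ with $I=\emptyset$ and $m=f'(\bar\rho)/\bar\rho$. If $\bar w=w_c$, it applies with $I=\Gamma$ and $Q\ge-Cb\ell^{-2}\|H\|_\Gamma^2$, and we use \eqref{inflow}. In both cases $\dot E\le E/(3|t|)$ for large $|t|$. Together with $E=O(t^{-2})$, this forces $E=0$.

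Thus, at $t=t_0$, every local limit of translates of $\psi$ is, up to a phase, either a translate of $\Phi_f$ in $x$ or a plane wave from a fixed compact family.

\emph{Continuation through the spike.} Let $\Delta_k$, $k\in\mathbb Z$, be a smooth partition of frequencies into unit intervals, and let
\[
\|u\|_{(j)}=\sum_k(1+|k|)^j\|\Delta_ku\|_\infty .
\]
These are the norms of the modulation spaces $M^{\infty,1}_j$ (cf. \cite{BeO}). The following facts are consequences of Young's inequality. The group $e^{it\partial_x^2/2}$ is bounded in each of these norms, locally uniformly in $t$, and
\begin{gather*}
\|u_1u_2\|_{(j)}\le C\big(\|u_1\|_{(j)}\|u_2\|_{(0)}+\|u_1\|_{(0)}\|u_2\|_{(j)}\big),\\
C^{-1}\|u\|_{C^j}\le\|u\|_{(j)}\le C\|u\|_{C^{j+2}} .
\end{gather*}
As $f$ is entire, solutions of \eqref{nls} are unique. They persist, with bounds on all derivatives, while $\|\psi\|_{(0)}$ is bounded.

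Fix $t_1\in(t_0,t_f)$. Suppose that, along a sequence $\ve\to0$, $\|\psi\|_{(0)}$ first reaches a large value $K$ at a time in $[t_0,t_1]$. Until then all derivatives are bounded. So every sequence of translates has a locally smooth limit, which solves the equation. By uniqueness it is a translate of $\Phi_f$ or one of the plane waves above. Hence $\limsup\|\psi\|_{C^2}$ is bounded, up to that time, by a constant independent of $K$. For large $K$ this is a contradiction.

So $\psi$ exists on $[t_0,t_1]$ with uniform bounds, and by uniqueness $e^{-i\theta_\ve}\psi\to\Phi_f$ there. \qed

\section{Appendix: Proof of Theorem \ref{T3}}

We return to the original units, and $w$ now denotes the dispersionless solution. After rescaling, $f'(1)=1$. The normalization \eqref{norm} is imposed only at the end, and preserves the properties proved below. Let
\[
\alpha=\frac{3+f''(1)}4>0,\qquad\vartheta=\frac{f''(1)-1}{f''(1)+3}\in(-1,1).
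\]
The Riemann invariants $r_\pm=\int_1^\rho c(\rho')\,d\rho'/\rho'\pm iv$ are transported with speeds $\mp i\Lambda_\pm$, where
\[
\Lambda_\pm=c\pm iv=1+\alpha(r_\pm+\vartheta r_\mp)+O(|r|^2).
\]
We show that the data are admissible if, for some large $N$ and small $\kappa$,
\begin{equation}\label{data}
|\alpha Ne^{N+1}r_\pm(x,0)-2\cos x|<\kappa e^{|\Im x|}\qquad(|\Im x|\le N+5).
\end{equation}
This condition is open. It holds for $1+\nu\cos x$ with $\nu=e^{-N-1}/(\alpha N)$ and $\kappa=O(1/N)$. Below, $o(1)$ refers to $N\to\infty$, $\kappa\to0$.

\subsection{Characteristic coordinates}
Put $r_\pm=r_\pm(\xi_\pm,0)$, where $|\Re\xi_\pm|<20$ and $|\Im\xi_\pm|<N+4$. Let $\zeta_\pm=\mp i\xi_\pm-N-1$ and $\partial_\pm=\partial/\partial\zeta_\pm$. We determine $x,t$ from
\[
dt=A_+d\zeta_++A_-d\zeta_-,\qquad dx=i\Lambda_-A_+d\zeta_+-i\Lambda_+A_-d\zeta_-,
\]
with $t=0$, $x=\xi_+$ and $A_\pm=1/(2c)$ on the diagonal $\xi_+=\xi_-$. These forms are closed if
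\begin{equation}\label{EPD}
\partial_-A_+=\partial_+A_-=-\frac{A_+\partial_-\Lambda_-+A_-\partial_+\Lambda_+}{2c}.
\end{equation}
Where $A_+A_-\ne0$, the inverse map gives a solution of the dispersionless system.

Let $g_\pm=e^{|\Im\xi_\pm|-N}$. Then $|r_\pm|+|\partial_\pm\Lambda_\pm|\le Cg_\pm/N$, and $g_\pm$ has bounded integral along any segment in the $\xi_\pm$ domain. Integrate \eqref{EPD} from the diagonal. In the norm $\max_\pm\sup|A_\pm|/(1+Kg_\pm)$ the integral operator has norm $O(1/K+1/N)$. So there is a holomorphic solution, bounded uniformly in $N$.

Now $\int A_\mp d\zeta_\mp=t$ and $\partial_\mp(t\mp ix)=(1-\Lambda_\pm)A_\mp$. Hence, up to $O(1/N)$,
\[
2A_\pm=1-\alpha t\,\partial_\pm r_\pm,\qquad t\mp ix-N=\zeta_\pm+1-\alpha t\,r_\pm .
\]
Let $s=t/N$. Where $\Im(\xi_+-\xi_-)>-10$ we have $|t|e^{\mp\Im\xi_\pm-N}\le C$, and \eqref{data} gives
\begin{equation}\label{model}
t\mp ix-N=\zeta_\pm+1-se^{\zeta_\pm}+o(1),\qquad2A_\pm=1-se^{\zeta_\pm}+o(1).
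\end{equation}
These relations may be differentiated, by Cauchy's estimates.

Without the error terms, \eqref{model} is solved by
\begin{equation}\label{tree}
se^{\zeta_\pm}=\sT(N-t-\log s\pm ix),\qquad\sT(y)=\sum_{n\ge1}\frac{n^{n-1}}{n!}e^{-n(1+y)} .
\end{equation}
Indeed $\sT e^{-\sT}=e^{-1-y}$. Near $0$, $1-\sT\sim\sqrt{2y}$. At the other points with $\Re y\ge0$, $|\Im y|\le\pi$, the function $\sT$ is analytic and $|\sT|<1$. So wherever the arguments of $\sT$ have real part at least $-o(1)$ and stay away from $2\pi i\mathbb Z$, the true map has a locally unique inverse within $o(1)$ of \eqref{tree}. By uniqueness, the resulting $w$ is periodic and real on the real axis.

\subsection{The branch point}
By \eqref{model}, $A_+$ and $A_-$ have a unique common zero near $\zeta_\pm=0$. By symmetry its image $(x_c,t_c)$ is real, and $t_c=N+o(1)$. On the curve $A_+=0$,
\[
dt=A_-d\zeta_-,\qquad dx=\lambda\,dt,\qquad dA_-=(A_--\tfrac12+o(1))\,d\zeta_- .
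\]
So for $N/2\le t\le t_c$ this curve has a point $x_*(t)=i(N-t-\log s)+o(1)$, with $\dot x_*=\lambda_*$. Put $h=\Im x_*=(1+o(1))(t_c-t)$. At this point $A_-=B$, where $2B=(1+o(1))(1-\sT(2h))$. In particular $|\dot w_*|\le C/|B|$, as required in (A2).

At fixed $t$, with $y=i(x-x_*)$, we have $\partial_y\zeta_\pm=\mp1/(2cA_\pm)$. Then \eqref{EPD} and \eqref{model} give
\begin{equation}\label{ode}
\partial_yA_\pm^2=\pm(\tfrac12-A_\pm)+o(1)\big(1+|A_\pm|^2/|A_\mp|\big).
\end{equation}
Start from the branch $A_+\approx\sqrt{y/2}$ at $y=0$. Continue along rays in the region $|y|\le\kappa'$, $0\le\Re y\le\frac32h$, where $\kappa'$ is small and fixed. There $|B^2-(\frac12-B)y|\asymp|B|^2+|y|$. So \eqref{ode} and a continuity argument give
\[
A_+^2\approx y/2,\qquad A_-^2\approx B^2-(\tfrac12-B)y,
\]
with relative errors $O(|y|^{1/2})+o(1)$. For $|y|\ge\kappa'/2$, the signs of $A_\pm$ show that this inverse is the one found above. Thus $w$ is defined for $|\Im x|\le h$, and for $0\le\Re y\le h$, $|\Im y|\le\pi$,
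\begin{equation}\label{Apm}
2A_+=(1+o(1))(1-\sT(y)),\qquad2A_-=(1+o(1))(1-\sT(2h-y)).
\end{equation}
This gives the derivative bounds in (A2), and the continuity of $w$ up to $t=t_c$.

For fixed data let $t\uparrow t_c$ and $y/h\to0$. Then $A_+/A_-\to0$, so $A_+^2/y$ tends to the value of $-\partial_+A_+/c$ at the critical point. Hence the increment of $\zeta_+$, divided by $\sqrt y$, has a limit, which is $-\sqrt2+o(1)$. The increment of $\zeta_-$ is $O(|y|h^{-1/2})$ and is negligible. So the limit in (A3) exists, with $\arg\beta=o(1)$. Lemma \ref{Lpole} gives the uniqueness of $Z_1$.

\subsection{The inequalities for $\Im\lambda$}
We have $\Im\lambda=-\Re\Lambda_+$. Integrate $\partial_y\Lambda_+$ using \eqref{Apm} when $|y|\le1$, and use \eqref{tree} otherwise. This gives
\[
t\big(\Lambda_+(x_*)-\Lambda_+(x)\big)=1-\sT(y)+\vartheta\big(\sT(2h)-\sT(2h-y)\big)+o\big(\min(1,|y|^{1/2})\big).
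\]
The inequality $|q-\cos\phi|\le1-q\cos\phi$, $0\le q\le1$, implies
\[
e^{-2nh}|1-\Re e^{ny}|\le1-\Re e^{-ny}\qquad(0\le\Re y\le h).
\]
The coefficients of $\sT$ are positive, so $|\Re(\sT(2h)-\sT(2h-y))|\le\Re(1-\sT(y))$. Since $|\vartheta|<1$, we conclude that
\begin{equation}\label{outf}
\Im(\lambda-\lambda_*)\ge\min(1,|y|^{1/2})/(CN),
\end{equation}
with $C$ independent of $N$. This completes (A2).

For $t\ge N/2$ put $h_0=h-4\theta'(t_c-1-t)_+^2/N^2$. If the constant $\theta'>0$ is small, \eqref{outf} gives the inequality in (A1).

For $t\le N/2$ choose a real function $\zeta_0(s)<\log2$ on $[0,\frac12]$, independent of $N$ and with $\zeta_0'<0$, such that $Y(s)=\zeta_0+1-se^{\zeta_0}$ equals $\log2-\theta'$ at $s=\frac12$. Put
\[
h_0=N-t+Y(s)+Ke^{-t}/N+\text{const},
\]
where the constant, which is $o(1)$, makes $h_0$ continuous. In this strip the arguments of $\sT$ in \eqref{tree} have real parts bounded below by a positive constant, so $w$ is defined there. In its upper half, $|e^{\zeta_+}|\le e^{\zeta_0}+o(1)$ by the positivity of the coefficients of $\sT$, and $N|r_-|\le Ce^{-t}+o(1)$. Therefore
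\[
N(\Im\lambda-\dot h_0)\ge-\zeta_0'(1-se^{\zeta_0})+(K-C)e^{-t}+o(1),
\]
which is positive for $K\ge C$. This proves (A1). \qed

\end{document}
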